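# Amenability and dynamic asymptotic dimension for arithmetic, discrete linear and hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the dynamic asymptotic dimension of every free action of Γ on a finite-dimensional compact metrizable space, when Γ is linear over a global field, a discrete linear group, a hyperbolic group, or an amenable linear group. It equals asdim Γ if the action is amenable, and is infinite otherwise. As an application, the action of $GL_n(\mathbb Z)$ on the real flag manifold is Borel hyperfinite. For groups of finite cohomological dimension we also settle Willett's question on arbitrary compact Hausdorff spaces.

## 1. Introduction

Let a countable group Γ act freely on a nonempty compact Hausdorff space $X$. Guentner, Willett and Yu [GWY] introduced the dynamic asymptotic dimension $\operatorname{dad}X$. Restricting covers to an orbit shows that $\operatorname{dad}X\ge\operatorname{asdim}\Gamma$. If $\operatorname{dad}X<\infty$, the action is topologically amenable [GWY, §8]. There are two basic questions.

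1. (Willett; see [P1].) Is $\operatorname{dad}X=\operatorname{asdim}\Gamma$ whenever $\operatorname{dad}X$ is finite?
2. When is $\operatorname{dad}X$ finite?

**Previous results.** Question 1 has a positive answer for zero-dimensional spaces [CJMST] and for isometric actions on doubling spaces [P1]. Pilgrim [P2] extended this to all finite-dimensional compact metrizable spaces.

The applications to operator algebras depend on Question 2. Finiteness is known for free actions of finitely generated nilpotent groups on finite-dimensional spaces [S, SWZ]. On zero-dimensional spaces it is known for a class of amenable groups containing the polycyclic groups and the lamplighter group [CJMST].

For nonamenable groups, most results concern particular actions: the examples constructed in [GWY], and versions for boundary actions of hyperbolic groups [BLR, NV1]. Naryshkin and Vaccaro [NV2] proved hyperfiniteness for all amenable free continuous actions of virtually free groups. The recent comparison theorems [GL, ET] apply to very general amenable actions, but do not bound dad.

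Our main theorem answers Question 2 for a large class of groups.

**Theorem A.** *Let Γ be an increasing union of a sequence of groups, each of which is*

- *(a) isomorphic to a discrete subgroup of a finite product $\prod_vGL_{n_v}(K_v)$, where the $K_v$ are local fields; or*
- *(b) word hyperbolic; or*
- *(c) finitely generated, amenable, and linear over some field.*

*Then every free action of Γ on a finite-dimensional compact metrizable space $X$ satisfies*
$$\operatorname{dad}X=\begin{cases}\operatorname{asdim}\Gamma&\text{if the action is amenable,}\\ \infty&\text{otherwise.}\end{cases}$$

A finitely generated linear group over a global field lies in some $GL_n(\mathcal O_S)$, which is of type (a). So the theorem covers every subgroup of $GL_n(\overline{\mathbb Q})$ or $GL_n(\overline{\mathbb F_p(t)})$, as well as every discrete subgroup of $GL_n(\mathbb R)$. It contains the computation in [P1] for translation actions on compact Lie groups. To my knowledge, finiteness for all amenable free actions was not known for $SL_n(\mathbb Z)$ with $n\ge3$, or for general hyperbolic groups, even on the Cantor set.

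**Corollary B.** *Let Γ be as in Theorem A, and suppose the groups in the union have finite asymptotic dimension. (This is automatic except for type (c) in characteristic zero.)*

1. *Every amenable free action on a finite-dimensional compact metrizable space $X$, minimal or not, satisfies*
$$\dim_{\rm nuc}(C(X)\rtimes\Gamma)+1\le(\operatorname{asdim}\Gamma+1)(\dim X+1).$$
2. *Every free Borel action admitting an equivariant Borel map to an amenable compact metrizable Γ-space is hyperfinite.*
3. *The orbit equivalence relation of $GL_n(\mathbb Z)$ on the manifold of complete flags in $\mathbb R^n$ is hyperfinite.*

No null set is discarded in (2) or (3), and (3) includes the non-free orbits.

We also remove all hypotheses on the space in Question 1 for the following groups.

**Theorem C.** *If Γ is countable and has finite cohomological dimension over $\mathbb Z$, then $\operatorname{dad}X\in\{\operatorname{asdim}\Gamma,\infty\}$ for every free action on a compact Hausdorff space $X$.*

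I do not settle Question 2 for arbitrary groups, or Question 1 for arbitrary groups on infinite-dimensional spaces.

**Method.** In ergodic theory, Furstenberg's lemma reduces a linear cocycle over an amenable action to triangular form; see [Z]. This cannot be done continuously in general. We prove a countable closed sum theorem for dad, which allows us to make the reduction separately on countably many closed sets, after passing to finite covers.

For triangular cocycles we contract the unipotent part and place markers along cosets of the diagonal group. This step draws on the flow-space method of [BLR] and on the use of general position in [S].

## 2. Permanence properties

Fix a proper length function on Γ, with balls $B_r$. Let $X$ be a free compact Γ-space. An *$r$-chain* is a sequence $x_0,\dots,x_k$ with $x_{i+1}\in B_rx_i$. A set is *$(r,M)$-small* if every $r$-chain in it satisfies $x_k\in B_Mx_0$. It is *$r$-small* if this holds for some $M$.

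For a closed set $Y\subset X$, not necessarily invariant, write $\operatorname{dad}Y\le d$ if, for every $r$, it is covered by $d+1$ closed $r$-small sets. A map φ on $Y$ is *equivariant* if $\varphi(\gamma y)=\gamma\varphi(y)$ whenever $y,\gamma y\in Y$. Preimages of small sets under equivariant maps to free Γ-spaces are small.

**Lemma 2.1.**
*(a) A closed $(r,M)$-small set has an open $(r,M)$-small neighbourhood.*
*(b) If $U$ is $(r,M)$-small and $V$ is $(M+2r,M')$-small, then $U\cup V$ is $(r,M'+2M+2r)$-small.*

*Proof.* (a) Call a sequence of distinct elements $1=\gamma_0,\dots,\gamma_k$ an *exit path* if $\gamma_{i+1}\in B_r\gamma_i$ and exactly the last element lies outside $B_M$. There are finitely many exit paths. A set $U$ is $(r,M)$-small exactly when $\bigcap_i\gamma_i^{-1}U=\emptyset$ for each of them. For compact $U$, these conditions persist on a neighbourhood.

(b) Consecutive visits of a chain to $V$ are at most $M+2r$ apart. The parts before the first visit and after the last have displacement at most $M+r$. ∎

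By (a), open covers give the same invariant, so our definition agrees with [GWY] when $Y=X$. Part (b) is the usual union argument for asymptotic dimension [BD].

**Lemma 2.2 (countable sum theorem).** *If a closed set $Y$ is a countable union of closed sets with $\operatorname{dad}\le d$, then $\operatorname{dad}Y\le d$.*

*Proof.* We first observe:

(∗) If $F\subset C$ are closed, and $F$ and all compact subsets of $C\setminus F$ have $\operatorname{dad}\le d$, then so does $C$.

Indeed, cover $F$ by open $(r,M)$-small sets $U_0,\dots,U_d$. Cover the compact remainder of $C$ by open $(M+2r)$-small sets $V_0,\dots,V_d$, and take the sets $U_j\cup V_j$. In particular, the lemma holds for finite unions.

Let $O$ be the set of points having a closed neighbourhood in $Y$ with $\operatorname{dad}\le d$. It is open in $Y$, and its compact subsets have $\operatorname{dad}\le d$. Suppose $Y\setminus O\neq\emptyset$. By Baire's theorem, some $y\in Y\setminus O$ has a closed neighbourhood $C$ in $Y$ such that $C\setminus O$ lies in one of the given sets. Then (∗) gives $y\in O$, a contradiction. ∎

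Until §8, all compact spaces are metrizable. Their locally closed subsets are σ-compact. So, to prove a bound on dad, we may cover $Y$ by countably many locally closed sets and treat only their compact subsets.

An *equivariant covering* of $Y$ is a closed set $\tilde Y\subset Y\times Z$, with $Z$ a compact Γ-space, such that $\tilde Y\to Y$ is a covering map and the fibres $\tilde Y_y\subset Z$ depend equivariantly on $y$.

**Lemma 2.3.** *An $l$-sheeted equivariant covering satisfies $\operatorname{dad}Y+1\le l(\operatorname{dad}\tilde Y+1)$.*

*Proof.* Fix $r>0$ and put $R=4lr$. Cover $\tilde Y$ by closed $3R$-small sets $C_0,\dots,C_d$. Choose continuous functions $f_j:X\times Z\to[0,1]$, equal to 1 on $C_j$, with $\{f_j>0\}$ still $3R$-small. Put
$$\phi_j(p)=\max_{\gamma\in B_R}(1-|\gamma|/R)f_j(\gamma p).$$
Then $\{\phi_j>0\}$ is $r$-small, and $|\phi_j(\gamma p)-\phi_j(p)|\le1/(4l)$ for $\gamma\in B_r$.

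Let $\phi_{j,1}(y)\ge\dots\ge\phi_{j,l}(y)$ be the values of $\phi_j$ on the fibre over $y$, and put $\phi_{j,l+1}=0$. These functions are continuous. The $l(d+1)$ closed sets
$$F_{j,k}=\{\phi_{j,k}-\phi_{j,k+1}\ge1/l\}$$
cover $Y$, because at each point some $\phi_{j,1}$ equals 1.

Suppose $y,\gamma y\in F_{j,k}$ with $\gamma\in B_r$. Because of the gap, γ carries the $k$ points over $y$ where $\phi_j$ is largest to the corresponding points over $\gamma y$. So $r$-chains in $F_{j,k}$ lift to $r$-chains in $\{\phi_j>0\}$, and $F_{j,k}$ is $r$-small. ∎

Recall that $X$ is *amenable* if for all $R,\varepsilon>0$ there are $L$ and a continuous map $\alpha:X\to\operatorname{Prob}(B_L)$ with $\|\alpha_{\gamma x}-\gamma\alpha_x\|_1<\varepsilon$ for all $x\in X$, $\gamma\in B_R$. Amenability passes to extensions and to subgroups.

**Lemma 2.4.** *Let $X$ be amenable. Let $\pi:Z\to T$ be an equivariant, locally trivial surjection of compact Γ-spaces, and let $\tau:Y\to T$ be continuous and equivariant. Put*
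$$Y'=\{(y,\mu)\in Y\times\operatorname{Prob}(Z):\pi_*\mu=\delta_{\tau(y)}\}.$$
*Then $\operatorname{dad}Y\le\operatorname{dad}Y'$.*

*Proof.* Local sections and a partition of unity give a continuous family of probability measures $\nu_t$ on the fibres $\pi^{-1}(t)$. Metrize the weak* topology by a metric dominated by the norm distance.

Cover $Y'$ by closed $(r,M)$-small sets $C_j$. Choose ε so that their ε-neighbourhoods in $X\times\operatorname{Prob}(Z)$ are still $(r,M)$-small. Take α for $M+r$ and ε, and define
$$\sigma(y)=\sum_\gamma\alpha_y(\gamma)\,\gamma\nu_{\gamma^{-1}\tau(y)}.$$
Then σ is continuous and $(y,\sigma(y))\in Y'$. Moreover $\|\sigma(\gamma y)-\gamma\sigma(y)\|<\varepsilon$ whenever $\gamma\in B_{M+r}$ and $y,\gamma y\in Y$.

The closed sets $F_j=\{y:(y,\sigma(y))\in C_j\}$ cover $Y$. If $F_j$ contained all the points $\gamma_iy$ for some exit path, then the ε-neighbourhood of $C_j$ would contain all the points $\gamma_i(y,\sigma(y))$. So $F_j$ is $(r,M)$-small. ∎

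The next lemma adapts the induction on dimension in [P2].

**Lemma 2.5.** *Let $X$ be finite-dimensional. Suppose every zero-dimensional compact Γ-space with a continuous equivariant map to $X$ has $\operatorname{dad}\le d$. Then $\operatorname{dad}X\le d$.*

*Proof.* We show that $\operatorname{dad}Y\le d$ for closed $Y\subset X$, by induction on $k=\dim Y$, starting with $Y=\emptyset$.

By the sum and separation theorems of dimension theory, $\dim\Gamma Y\le k$, and $X$ has a countable base whose boundaries meet $\Gamma Y$ in dimension less than $k$. Let $\mathcal A$ be the Boolean algebra generated by the translates of this base. Then $\dim(Y\cap\partial A)<k$ for each $A\in\mathcal A$.

The Stone space of $\mathcal A$ maps continuously and equivariantly to $X$, by sending an ultrafilter to its limit. So it has a clopen cover by $d+1$ sets that are $(r,M)$-small for some $M$. Evaluating on principal ultrafilters gives a cover of $X$ by $(r,M)$-small sets $A_0,\dots,A_d\in\mathcal A$.

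The compact set $Y\setminus\bigcup_j\operatorname{int}A_j$ has dimension less than $k$. By induction it is covered by $d+1$ open $(M+2r)$-small sets. Apply Lemma 2.1(b). ∎

Finally we record the standard passage from multiplicity to colours.

**Lemma 2.6.** *Suppose that for every $R$ there is a locally constant map $c$ from $X$ to the nonempty finite subsets of Γ, such that $z(x)=c(x)x$ takes at most $m$ values on each ball $B_Rx$. Then $\operatorname{dad}X<m$.*

*Proof.* Take $R=mr$. The clopen sets $U_j=\{x:z(B_{jr}x)=z(B_{(j+1)r}x)\}$, for $0\le j<m$, cover $X$. The family $z(B_{jr}x)$ is constant along $r$-chains in $U_j$, and its members lie within a bounded distance of $x$. So $U_j$ is $r$-small. ∎

## 3. Triangular cocycles

In §§3–4, Γ is a discrete subgroup of $G=\prod_vGL_{n_v}(K_v)$, and $n=\sum n_v$. Give $K_v^{n_v}$ its Euclidean or Hermitian norm if $K_v$ is archimedean, and the supremum norm for the normalized absolute value otherwise. Let $\|\cdot\|$ be the maximum over $v$ of the operator norms, and put
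$$\ell(g)=\log\bigl(1+\max(\|g-1\|,\|g^{-1}-1\|)\bigr),\qquad d(g,h)=\ell(g^{-1}h).$$
This is a proper left-invariant metric on $G$. Write $\mathsf B(g,t)$ for its closed balls. With $D=2n^2$ and a constant $c>0$, we have
$$\ell(q^{-1}uq)\le e^{2\ell(q)}\ell(u),\qquad \operatorname{Haar}\mathsf B(g,\varepsilon)\ge c\,\varepsilon^D\quad(0<\varepsilon\le1).\tag{1}$$

Fix a block decomposition in each factor. Let $N$ be the group of block upper unipotent matrices. Let $Q$ be the group of block diagonal matrices whose blocks are scalar multiples of linear isometries. Then $H=N\rtimes Q$ is a closed subgroup of $G$.

The logarithms of the norms of the blocks define a homomorphism $\chi:Q\to\mathbb R^k$, where $k\le n$. It satisfies $\|\chi(q)\|_\infty\le\ell(q)\le\|\chi(q)\|_\infty+\log3$. Put $m=33^n$. Comparing volumes in $\mathbb R^k$ gives:
$$\text{for }L\ge20,\text{ every }(L/2)\text{-separated subset of }Q\cap\mathsf B(1,4L)\text{ has at most }m\text{ points.}\tag{2}$$

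**Proposition 3.1.** *Suppose $X$ has a continuous equivariant map $y\mapsto\bar y$ to a free zero-dimensional compact Γ-space $X_0$. Let $Y\subset X$ be closed. Let $s:Y\to G$ be continuous, with $\gamma s(y)\in s(\gamma y)H$ whenever $y,\gamma y\in Y$. Then $\operatorname{dad}Y<(D+1)(m+1)$.*

*Proof.* Fix $r$. For $\gamma\in B_r$ and $y,\gamma y\in Y$, write
$$s(y)^{-1}\gamma^{-1}s(\gamma y)=uq,\qquad u\in N,\ q\in Q.\tag{3}$$
These $u$ and $q$ range over compact sets. Choose $b\ge1$ with $\ell(q)\le b-1$ for all such $q$, and put $L=20(m+1)b$.

Call a family of structures on $G$, indexed by $x\in X_0$, *admissible* if it is Γ-equivariant and its restriction to each bounded subset of $G$ is locally constant in $x$.

**Step 1: a coloured net.** We construct an admissible family of $\frac12$-separated sets $\mathcal N_x\subset G$, with every point of $G$ at distance less than 1 from $\mathcal N_x$. We also construct admissible colourings of these sets by $1,\dots,C$, in which distinct points at distance at most $L$ have different colours.

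Let $P=\bigsqcup_k\Gamma p_k$ be the preimage of a maximal $\frac14$-separated subset of $\Gamma\backslash G$. It is locally finite. For each $k$, freeness gives a finite clopen partition of $X_0$ into sets $U$ such that $\gamma U\cap U=\emptyset$ whenever $\gamma\ne1$ and $d(\gamma p_k,p_k)\le L$.

Number all the pairs $(k,U)$. Given $x$, let the *priority* of $\gamma p_k$ be the number of the pair $(k,U)$ with $\gamma^{-1}x\in U$. Priorities are admissible, and distinct points at distance at most $L$ have distinct priorities.

In order of priority, greedily select a maximal $\frac12$-separated subset $\mathcal N_x\subset P$, and then greedily colour it. Each decision depends on finitely many priorities, so the result is admissible. The number of colours is bounded by the largest size of a $\frac12$-separated subset of an $L$-ball.

Put $R=(C+3)L$. In the next two steps we suppress $x$.

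**Step 2: markers.** Given a radius function $\rho:\mathcal N\to[1,2]$, define
$$S(g)=\{p\in\mathcal N:d(p,gQ)<\rho(p)\}.$$
Go through $S(g)$ in order of colour, keeping a point if no previously kept point is at distance at most $L$ from it. Call the resulting set $T(g)$. It has the following properties.

- (i) $S(g)$ and $T(g)$ depend only on $gQ$.
- (ii) $T(g)$ meets $\mathsf B(g,L+1)$.
- (iii) $T(g)\cap\mathsf B(g,3L)$ has at most $m$ points.
- (iv) If $S(g)$ and $S(g')$ agree on $\mathsf B(g,R)$, then $T(g)$ and $T(g')$ agree on $\mathsf B(g,3L)$.

For (ii), note that $S(g)$ meets $\mathsf B(g,1)$. For (iii), move each point by less than 2 into $gQ$ and apply (2). For (iv), each decision depends only on points within distance $CL$.

**Step 3: radii in general position.** We find $\delta\in(0,1)$ and admissible radius functions $\rho_0,\dots,\rho_D$ such that every $g\in G$ is *$i$-stable* for some $i$. By this we mean
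$$|d(p,gQ)-\rho_i(p)|>\delta\quad\text{for all }p\in\mathcal N\cap\mathsf B(g,R).$$

If $g\in\mathsf B(p,R+1)$, then a point $gq$ of $gQ$ nearest to $p$ has $\ell(q)\le2R+2$. By (1), with $\lambda=e^{4R+4}$,
$$|d(p,gQ)-d(p,g'Q)|\le\lambda\,d(g,g')\qquad\text{for }g,g'\in\mathsf B(p,R+1).\tag{4}$$

Let $J$ be a large integer and put $\delta=1/(5J)$. For fixed $p$, the $J$ sets
$$W(p,t)=\{g\in\mathsf B(p,R+1):|d(p,gQ)-t|\le2\delta\},\qquad t=1+j/J,\quad 0\le j<J,$$
are disjoint. Put $E_0=G$. Given $E_i$, let $\rho_i(p)$ be the least of these $t$ that minimizes the left Haar measure of $E_i\cap W(p,t)$. Then put
$$E_{i+1}=E_i\cap\bigcup_{p\in\mathcal N}W(p,\rho_i(p)).$$
This rule is left-invariant, and $\rho_i(p)$ depends only on the net in a bounded neighbourhood of $p$. So each $\rho_i$ is admissible.

Let $e_i$ be the supremum over $g$ of the measure of $E_i\cap\mathsf B(g,R+1)$. A ball of radius $2R+2$ contains at most $C'$ net points, where $C'$ is independent of $J$ and $x$. Hence $e_{i+1}\le C'e_i/J$. For large $J$ we get
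$$e_{D+1}\le e_0(C'/J)^{D+1}<c\,(\delta/\lambda)^D.$$
By (1), every ball $\mathsf B(g,\delta/\lambda)$ then contains a point $g'\notin E_{D+1}$. For some $i\le D$, this $g'$ lies in none of the sets $W(p,\rho_i(p))$. By (4), $g$ is $i$-stable.

Write $S_i,T_i$ for the sets of Step 2 associated with $\rho_i$.

**Step 4: the cover.** Choose a block scalar matrix $a$ whose scalars decrease so rapidly in absolute value that $\ell(a^{-1}ua)\le\delta/\lambda$ for every $u$ in (3). Put $g_y=s(y)a$. Since $a$ commutes with $Q$, (3) becomes
$$\gamma^{-1}g_{\gamma y}=g_yu'q,\qquad \ell(u')\le\delta/\lambda,\quad \ell(u'q)\le b.\tag{5}$$

For $0\le j\le m$ put $L_j=L+2+2jb$. The intervals $[L_j,L_j+b]$ are disjoint and lie below $2L$. Let $O_{ij}$ be the set of $y\in Y$ such that, for the net $\mathcal N_{\bar y}$:

- $g_y$ is $i$-stable, and
- no $p\in T_i(g_y)$ satisfies $L_j\le d(p,g_y)\le L_j+b$.

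By Step 3 and (iii), these $(D+1)(m+1)$ sets cover $Y$.

They are also relatively open. Let $y\in O_{ij}$ and let $y'$ be near $y$. Admissibility and local finiteness show that $g_{y'}$ is $i$-stable, and that the coloured sets $S_i$ for $y$ and $y'$ agree on $\mathsf B(g_y,R)$. So the markers agree on $\mathsf B(g_y,3L)$, and the second condition persists.

For $y\in O_{ij}$ let
$$Z(y)=\{p\in T_i(g_y):d(p,g_y)<L_j\}.$$
This set is nonempty by (ii). We claim that $Z(\gamma y)=\gamma Z(y)$ whenever $\gamma\in B_r$ and $y,\gamma y\in O_{ij}$.

Work with the net $\mathcal N_{\bar y}$, and put $g=g_y$ and $g'=\gamma^{-1}g_{\gamma y}$. By (i), (4), (5) and stability, $S_i(g)$ and $S_i(g')$ agree on $\mathsf B(g,R)$. By (iv), their markers agree on $\mathsf B(g,3L)$. Now $d(g,g')\le b$, and neither $g$ nor $g'$ has a marker at a distance in $[L_j,L_j+b]$. So the same markers lie at distance less than $L_j$ from $g$ and from $g'$. By equivariance, this is the claim.

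Therefore, if any $r$-chain in $O_{ij}$ joins $y$ to $\gamma y$, then $d(g_y,\gamma^{-1}g_{\gamma y})\le4L$. The points $g_y$ range over a compact set and Γ is discrete, so only finitely many γ occur. Thus $O_{ij}$ is $r$-small. ∎

## 4. Reduction to triangular form

A *shape* on a finite-dimensional vector space over a local field $K$ is an inner product up to positive scalars if $K$ is archimedean. Otherwise it is a lattice up to multiplication by $K^\times$.

An *invariant subbundle* over $Y$ is a continuous equivariant map from $Y$ to a Grassmannian of some $K_v^{n_v}$. Let $W\subset W'$ be invariant subbundles, and let $E=W'/W$ have rank $q\ge2$. The following is a topological form of Furstenberg's lemma.

**Lemma 4.1.** *Suppose there is a continuous equivariant family of probability measures $\mu_y$ on $\mathbb P(E_y)$. Then $Y$ is a countable union of closed sets, each having an equivariant covering with at most $l(q)$ sheets over which $E$ has either a continuous equivariant shape or a proper nonzero invariant subbundle. Here $l(q)$ depends only on $q$.*

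*Proof.* After passing to finitely many closed subsets, trivialize $E$ as $Y\times K^q$. For $1\le k<q$, let $h_k(y)$ be the largest $\mu_y$-mass of the projectivization of a $k$-dimensional subspace, and put $h_0=0$. Mass is jointly upper semicontinuous in $y$ and the subspace. So each $h_k$ is upper semicontinuous.

**Case 1: the open set $\{h_{q-1}<1/q\}$.** Restrict to a compact subset. By compactness there are $\beta<1/q$ and $\varepsilon\in(0,1)$ such that
$$\mu_y\{[w]:|\varphi(w)|\le\varepsilon\|w\|\}\le\beta$$
for all $y$ and all linear functionals φ of norm one.

Identify the space $\mathcal S$ of shapes with the set of norms $\nu(w)=|\det g|^{-1/q}\|gw\|$, where $g\in GL_q(K)$. Define
$$\Phi_y(\nu)=\int\log\frac{\nu(w)}{\|w\|}\,d\mu_y([w]).$$
By the Cartan decomposition, ν has singular values $\lambda_1\ge\dots\ge\lambda_q$ with product 1. Thus $\nu(w)\ge\lambda_1^{1-q}\|w\|$, and $\nu(w)\ge\lambda_1|\varphi(w)|$ for some φ of norm one. It follows that
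$$\Phi_y(\nu)\ge(1-\beta)\log(\varepsilon\lambda_1)-\beta(q-1)\log\lambda_1\ge(1-\beta q)\log\lambda_1+\log\varepsilon.$$
So $\Phi_y$ tends to infinity on $\mathcal S$, uniformly in $y$. Hence $\Psi_y=\Phi_y-\min\Phi_y$ is jointly continuous, and the sets $\{\Psi_y\le1\}$ lie in a single compact set. Changing the reference norm $\|\cdot\|$ changes $\Phi_y$ by an additive constant, so $\Psi_y$ is equivariant.

If $K$ is archimedean, integrate the forms $\nu^2$ with weight $\max(0,1-\Psi_y(\nu))$ against the invariant measure on $\mathcal S$. This gives a continuous equivariant shape.

If $K$ is nonarchimedean, then $\mathcal S$ is discrete. The finite set $\Sigma_y=\{\Psi_y=0\}$ is constant on each of finitely many locally closed sets. The ultrametric norm $\max_{\nu\in\Sigma_y}\nu$ is equivariant up to positive scalars. Its balls form a chain of lattices stable under $K^\times$, so they represent at most $q$ shapes. On compact subsets of the locally closed sets, these shapes form the required covering. For the ambient compact Γ-space, take the one-point compactification of the space of triples consisting of $W$, $W'$ and a shape on $W'/W$.

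**Case 2: the set $\{h_{q-1}\ge1/q\}$.** Put $\theta_{q-1}=1/q$ and $\theta_{k-1}=\theta_k^2/10$. Considering the least $k$ with $h_k\ge\theta_k$, we see that this set is covered by the locally closed sets
$$\{h_{k-1}<\theta_{k-1},\ \ t\le h_k<3t/2\},\qquad 1\le k<q,\quad t=(3/2)^j\theta_k,\quad j\ge0.$$
Let $F$ be a compact subset of one of them. Call a $k$-dimensional subspace *heavy* at $y$ if its mass is at least $t$. The set $\tilde F$ of pairs $(y,U)$ with $U$ heavy at $y$ is compact and maps onto $F$.

Distinct heavy subspaces overlap in mass less than $\theta_{k-1}$. If there were $\lceil2/\theta_k\rceil\le3/\theta_k$ of them at one point, their union would have mass at least $2-9/20>1$. So the fibres of $\tilde F$ have at most $3/\theta_1$ points.

The map $\tilde F\to F$ is locally injective. Otherwise, pairs of distinct heavy subspaces would converge to a single subspace. By upper semicontinuity its mass would be at least $2t-\theta_{k-1}\ge3t/2$, which is excluded.

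Consequently the fibre cardinality is upper semicontinuous, so its level sets are locally closed. Over a compact subset of a level set, $\tilde F$ is an equivariant covering. It carries the tautological invariant subbundle $(y,U)\mapsto U$. ∎

**Proposition 4.2.** *There is $d(n)<\infty$ such that every amenable free action of Γ on a zero-dimensional compact space $X_0$ has $\operatorname{dad}X_0\le d(n)$.*

*Proof.* Consider closed subsets $Y$ of spaces $X_0\times Z$, with $Z$ a compact Γ-space. These ambient spaces are free and amenable. A *reduction* on $Y$ consists of:

- a flag of invariant subbundles from $0$ to $K_v^{n_v}$, for each $v$;
- continuous equivariant shapes on some of the successive quotients.

Its *complexity* is the sum of $2\operatorname{rank}E-1$ over the quotients $E$ without a shape. Giving such a quotient a shape lowers the complexity, and so does splitting it in two. The trivial reduction on $X_0$ has complexity less than $2n$. We bound $\operatorname{dad}Y$ in terms of $n$ and the complexity, by induction.

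Suppose the complexity is zero. Locally on $Y$, choose continuous bases adapted to the flags. Adapt them also to the shapes: use Gram–Schmidt in the archimedean quotients, and a locally constant change of basis in the others. These bases define a continuous map $s$ into $G$. The matrix $s(\gamma y)^{-1}\gamma s(y)$ preserves the standard flags and shapes, so it lies in $H$. Proposition 3.1 and Lemma 2.2 give the bound.

Otherwise choose a quotient $E=W'/W$ without a shape. If it has rank one, it has a unique shape. If not, apply Lemma 2.4, where $T$ is the partial flag variety of pairs $W\subset W'$ and $Z$ is the variety of triples $W\subset U\subset W'$ with $\dim U/W=1$. Replacing $Y$ by $Y'$, we obtain the hypothesis of Lemma 4.1.

Each covering provided by that lemma carries a reduction of smaller complexity. The inductive hypothesis and Lemmas 2.3 and 2.2 finish the proof. ∎

## 5. Hyperbolic groups

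**Proposition 5.1.** *If Γ is hyperbolic, then dad is uniformly bounded over its amenable free actions on zero-dimensional compact spaces.*

*Proof.* We may assume Γ is infinite. We use word length.

**Step 1: extensions of the boundary.** This step follows the idea of [NV1]. Let $X$ be free and zero-dimensional, with a continuous equivariant map $\xi:X\to\partial\Gamma$. Through $\gamma\mapsto\gamma^{-1}x$, each orbit is a copy of the Cayley graph with a preferred boundary point.

Rays to nearby boundary points stay close for a long time. So there is a constant κ such that, for every $t$, there is a locally constant map $u:X\to\Gamma$ with $u(x)$ within κ of the time-$t$ point of a ray from 1 to $\xi(x)$. Fix $t$ large in terms of Γ, and put $f(x)=u(x)^{-1}x$.

Each step of $f$ has bounded length and decreases a Busemann function of the preferred point by at least $t/2$. So the trajectories of $f$ are uniform quasigeodesics converging to that point. Stability of quasigeodesics gives a constant $C=C(\Gamma)$ with the following property. For each $R$ there is $T$ such that, for each $x$, all trajectories starting in $B_Rx$ enter one common $C$-ball within $T$ steps.

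Choose a clopen colouring of $X$, with $c$ colours say, in which $x$ and $f^ix$ have different colours for $1\le i\le T$. Along a trajectory, select a maximal set of times with gaps greater than $T$, greedily by colour. Whether a time $i\ge cT$ is selected depends only on the colours at times within $cT$ of $i$.

Let $A$ be the clopen set of points whose trajectory has time $cT$ selected. Then $f^ix\in A$ exactly when time $i+cT$ is selected for $x$. So visits to $A$ are more than $T$ apart, and every $2T+1$ consecutive times include one.

Let $z(y)$ be the first point of $A$ on the trajectory of $y$ at a time at least $T$. For $y\in B_Rx$, it has the form $f^iw$, with $w$ in the common $C$-ball and $0\le i\le3T$. So $z$ takes at most $3|B_C|$ values on $B_Rx$. By Lemma 2.6, $\operatorname{dad}X<3|B_C|$.

The boundary is finite-dimensional. Lemma 2.5 therefore gives $\operatorname{dad}(X_0\times\partial\Gamma)<3|B_C|$ for every free zero-dimensional $X_0$.

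**Step 2: amenable actions.** Let $X_0$ also be amenable. By Lemma 2.4, it suffices to bound the dad of $X_0\times\operatorname{Prob}(\partial\Gamma)$. Let $h(\mu)$ be the largest mass of an atom of μ. This function is upper semicontinuous.

The action on $\{h<\frac12\}$ is proper. Indeed, suppose $\gamma_i\to\infty$, $\mu_i\to\mu$ and $\gamma_i\mu_i\to\nu$. Along a subsequence, $\gamma_i$ converges to a constant $a$, locally uniformly off a point $b$. Then $\nu\{a\}+\mu\{b\}\ge1$, so μ and ν cannot both lie in $\{h<\frac12\}$. Hence compact subsets of this part have dad zero.

Now consider a compact subset of $\{\frac12\le h<1\}$ or of $\{h=1\}$. Each measure has one or two atoms of mass at least $\frac12$, and two such atoms cannot converge to the same point. As in Case 2 of Lemma 4.1, these atoms form equivariant coverings with at most two sheets over countably many closed sets. Each covering maps equivariantly to $X_0\times\partial\Gamma$. Apply Step 1 and Lemmas 2.3 and 2.2. ∎

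## 6. Amenable linear groups

**Proposition 6.1.** *Let Γ be a finitely generated amenable linear group. In characteristic zero, assume $\operatorname{asdim}\Gamma<\infty$. Then dad is uniformly bounded over its free actions on zero-dimensional compact spaces.*

*Proof.* We may pass to a normal subgroup $\Gamma_0$ of finite index, by applying Lemmas 2.2 and 2.3 to $X\times\Gamma/\Gamma_0\to X$. By the Tits alternative and the Lie–Kolchin theorem, we may thus assume that Γ consists of upper triangular $n\times n$ matrices. We may also assume that its diagonal image is free abelian. This gives a surjection $\pi:\Gamma\to\mathbb Z^k$ with unipotent kernel.

In characteristic zero, the kernel is torsion-free nilpotent. Its Hirsch length is finite, because Hirsch length equals asymptotic dimension for finitely generated nilpotent groups [BD]. A finitely generated torsion-free solvable group of finite Hirsch length is linear over $\mathbb Q$ [W]. So Proposition 4.2 applies.

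Now suppose the characteristic is $p$. Choose a finite symmetric generating set consisting of lifts of the vectors $\pm e_i$ and elements of $\ker\pi$. Then $\pi(B_t)$ is the $\ell^1$-ball of radius $t$. Let
$$U_R=\langle B_R\cap\ker\pi\rangle.$$
Any product of $n$ strictly upper triangular matrices vanishes. So the entries of elements of $U_R$ are polynomials over $\mathbb F_p$, of degree at most $nR$, in the entries of the generators. Hence $\log|U_R|$ is bounded by a polynomial in $R$.

Fix $L$ and let $R\gg L$. Join the orbits $U_Rx$ and $U_R\eta x$ whenever $\eta\in B_L$ and $\pi(\eta)\ne0$. By freeness this graph has no loops. Greedy colouring along a fine clopen partition gives a continuous proper colouring ω with $c=|U_R||B_L|+1$ colours.

For $\gamma\in B_{R/2}$ put $\omega_x(\pi\gamma)=\omega(U_R\gamma x)$. This is well defined, by the definition of $U_R$. On the ball of radius $R/4$ in $\mathbb Z^k$, distinct points within distance $L$ receive different colours. On the same ball, $\omega_{\eta x}(a)=\omega_x(a+\pi\eta)$ for $\eta\in B_L$.

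In a properly $c$-coloured graph of degree at most Δ, a maximal independent set can be computed by a local rule of radius $O_\Delta(\log^*c)$ [L]. Apply this to the graph on $\mathbb Z^k$ joining points within distance $L$. For large $R$, the rule looks no further than $R/8$. So it determines sets $T_x$ on the ball of radius $2L$ with these properties:

- points of $T_x$ are more than $L$ apart;
- $T_x$ has a point of norm at most $L$;
- $T_{\eta x}=T_x-\pi\eta$ on the ball of radius $L$, for $\eta\in B_L$.

Choose $\gamma_x\in B_L$, locally constant in $x$, with $\pi\gamma_x\in T_x$. Put $z(x)=U_R\gamma_xx$. For $\eta\in B_L$, the value $z(\eta x)$ is determined by the point $\pi(\gamma_{\eta x}\eta)\in T_x$. There are at most $5^k$ such points. Lemma 2.6 gives $\operatorname{dad}X<5^k$. ∎

## 7. Proofs of Theorem A and Corollary B

**Proof of Theorem A.** Nonamenable actions have infinite dad, so assume the action is amenable. For an increasing union of groups, both dad and asdim are the suprema of their values on the subgroups. We may therefore assume that Γ has one of the three types, and that $\operatorname{asdim}\Gamma<\infty$.

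Every zero-dimensional compact Γ-space mapping to $X$ is free and amenable. Propositions 4.2, 5.1 and 6.1 bound its dad uniformly. By Lemma 2.5, $\operatorname{dad}X<\infty$. Pilgrim's theorem [P2] then gives $\operatorname{dad}X=\operatorname{asdim}\Gamma$. ∎

**Proof of Corollary B.** (1) Combine Theorem A with the bound
$$\dim_{\rm nuc}(C(X)\rtimes\Gamma)+1\le(\operatorname{dad}X+1)(\dim X+1)$$
from [GWY, §8].

(2) Let $Y$ be the free Borel Γ-space and $Z$ the amenable compact space. For each $\gamma\ne1$, choose a finite Borel partition of $Y$ into sets $A$ with $\gamma A\cap A=\emptyset$ [KST]. Consider the invariant Boolean algebra generated by these sets and the preimages of a countable base of $Z$.

Its Stone space is free. It maps continuously and equivariantly to $Z$, so it is amenable. It also receives an equivariant Borel map from $Y$. Pulling back the covers given by Theorem A shows that each group in the union acts on $Y$ with finite Borel asymptotic dimension. By the union theorem of [CJMST], an increasing union of such actions generates a hyperfinite relation.

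(3) Let $\Gamma=GL_n(\mathbb Z)$. Its action on the flag manifold is amenable, because Γ is discrete and the real upper triangular group is amenable [BO, §5.4].

Let Λ be the stabilizer of a flag. Its Zariski closure $\mathbf H$ is defined over $\mathbb Q$ and also fixes the flag, so $\Lambda=\Gamma\cap\mathbf H$. In particular, only countably many stabilizers occur.

The group $N_\Gamma(\Lambda)/\Lambda$ embeds in the rational points of $N_{GL_n}(\mathbf H)/\mathbf H$, so it is linear over $\mathbb Q$. It acts amenably on the closed set of Λ-fixed flags: restrict the action to $N_\Gamma(\Lambda)$ and push the witnessing measures to the quotient. It acts freely on the Borel set $F_\Lambda$ of flags whose stabilizer is exactly Λ.

Its orbit relation on $F_\Lambda$ is the restriction of the Γ-orbit relation, and is hyperfinite by (2). Hyperfiniteness passes from a complete section to its saturation, and to countable unions of invariant Borel sets [JKL]. The sets $\Gamma F_\Lambda$ cover the flag manifold. ∎

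## 8. Proof of Theorem C

Now $X$ is any compact Hausdorff space with a free action of Γ. Assume $m=\operatorname{dad}X<\infty$, and put $d=\operatorname{asdim}\Gamma\le m$. The group Γ is torsion-free, and it acts freely on a contractible simplicial complex $E$ of some finite dimension $k$. Put $J=(m+1)(k+1)$.

**Claim.** *For every $R$ there are a closed cover $F_1,\dots,F_J$ of $X$ and continuous maps $u_i:F_i\to\Gamma$ such that $u_i(\gamma y)=\gamma u_i(y)$ whenever $\gamma\in B_R$ and $y,\gamma y\in F_i$.*

It suffices to cover each closed $(R,M)$-small set $C$ by $k+1$ such sets. Let ∼ be the relation of being joined by an $R$-chain in $C$. Only finitely many patterns of chains without repetition can occur, so ∼ is closed. Hence $C/{\sim}$ is compact Hausdorff.

Given $y\in C$, choose an open set $O\ni y$ with $\gamma O\cap O=\emptyset$ for $1\ne\gamma\in B_{3M}$. On the open set $B_MO$, define the locally constant map $u(\gamma o)=\gamma$. If $y'\sim\gamma y'$ and both points lie in $B_MO$, then $u(\gamma y')=\gamma u(y')$. The classes contained in $B_MO$ form an open neighbourhood of the class of $y$ in $C/{\sim}$.

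Average the point masses $\delta_u$ using a partition of unity on $C/{\sim}$. This gives a continuous map $f:C\to\operatorname{Prob}(B_M)$ with $f(\gamma y)=\gamma f(y)$ whenever $y\sim\gamma y$.

Since Γ is torsion-free, it acts freely on the full simplicial complex with vertex set Γ. That complex therefore maps equivariantly to the contractible complex $E$. Compose $f$ with this map.

For $0\le j\le k$, let $E_j$ be the union of the closed stars, in the second barycentric subdivision, of the barycentres of the $j$-simplices of $E$. The sets $E_j$ cover $E$. The stars making up $E_j$ are disjoint and freely permuted, so $E_j$ has a continuous equivariant map to Γ. Pulling back these sets and maps to $C$ proves the claim.

Now fix $r$. Starting with $r_1=r$, successively choose covers $V^i_0,\dots,V^i_d$ of Γ by $(r_i,M_i)$-small sets, for $1\le i\le J$. Take each $r_{i+1}$ large enough in terms of the earlier constants for Lemma 2.1(b) to apply. These choices depend only on Γ, $r$ and $J$.

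Apply the claim with $R=r_J$. The sets $u_i^{-1}(V^i_j)$ are closed and $(r_i,M_i)$-small. By Lemma 2.1(b), the $d+1$ closed sets $\bigcup_iu_i^{-1}(V^i_j)$ are $r$-small, and they cover $X$. Hence $\operatorname{dad}X=d$. ∎
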